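\documentclass[twoside]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathptmx}

\theoremstyle{plain}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{corollary}[theorem]{\sc Corollary}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{question}[theorem]{\sc Questions}

\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\renewcommand{\AA}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\fm}{{\mathfrak m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Kodaira vanishing for Calabi--Yau and other threefolds\\ in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that there is an absolute constant $p_0$ such that Kodaira's vanishing theorem holds on all smooth projective Calabi--Yau threefolds in characteristic $p\ge p_0$. More generally, it holds for an ample divisor $L$ on a smooth projective threefold $X$ whenever $(1-\epsilon)L-K_X$ is nef and $p\ge p_0(\epsilon)$. The constant $1$ cannot be increased. We assume neither liftability nor any bound on the degree of $X$. The main step, valid in every dimension, shows that in large characteristic a sufficiently positive subsheaf of the tangent bundle forces the existence of free rational curves.
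\end{abstract}

\section{Introduction}

Let $X$ be a smooth projective variety over an algebraically closed field of characteristic $p>0$ and let $L$ be an ample divisor on $X$. Kodaira's vanishing $H^i(X,K_X+L)=0$, $i>0$, fails in every characteristic \cite{Ra}. It holds if $p\ge \dim X$ and $X$ lifts modulo $p^2$ \cite{DI}. This criterion does not settle the case of Calabi--Yau threefolds. Non-liftable ones were constructed by Hirokado \cite{Hi}, Schr\"oer \cite{Sc}, Langer \cite{La3} and, in characteristic $5$, by Burek, Chmiel, Cynk and Oczko \cite{BCCO}. It is not known whether such examples disappear for large $p$. Nor is it known whether Calabi--Yau threefolds form a bounded family, so one cannot argue by spreading out from characteristic zero.

Our main result shows that vanishing holds for large $p$ whatever the answers to these questions are.

\begin{theorem}\label{main}
For every $\epsilon>0$ there exists $p_0(\epsilon)$ with the following property. Let $X$ be a smooth projective threefold in characteristic $p\ge p_0(\epsilon)$ and let $L$ be an ample divisor such that $(1-\epsilon)L-K_X$ is nef. Then
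$$H^i(X,K_X+L)=0\quad\hbox{for all } i>0.$$
\end{theorem}

\begin{corollary}\label{CY}
There exists an absolute constant $p_0$ such that the following hold for every smooth projective threefold $X$ in characteristic $p\ge p_0$.
\begin{enumerate}
\item If $-K_X$ is nef, e.g., if $X$ is Calabi--Yau, then Kodaira's vanishing holds for all ample divisors on $X$.
\item If $K_X\equiv 0$, then every ample divisor $L$ has a non-zero section. In fact, $h^0(X,L)\ge L^3/7$.
\item If $K_X$ is ample, then $H^i(X,mK_X)=0$ for all $i>0$ and $m\ge 3$.
\end{enumerate}
\end{corollary}

The last assertion is a $3$-dimensional analogue of Ekedahl's vanishing theorem for surfaces of general type \cite{Ek2}. Theorem \ref{main} becomes false, for all large $p$, if $1-\epsilon$ is replaced by $1+\epsilon$ (see Proposition \ref{sharp}).

\medskip

Theorem \ref{main} follows from two results that hold in higher dimensions as well. The first one identifies the failure of Kodaira's vanishing in degree $2$ with the presence of $L$ in the cotangent bundle.

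\begin{theorem}\label{iso}
For $n\ge 3$ and $c\ge 0$ there exists $p_1(n,c)$ with the following property. Let $X$ be a smooth projective $n$-fold in characteristic $p\ge p_1(n,c)$ and let $L$ be an ample divisor such that $cL-K_X$ is nef. Then
$$H^1(X,-L)=0\quad\hbox{and}\quad H^2(X,-L)\simeq H^0(X,\Omega_X(-L)).$$
\end{theorem}

The second one is a form of Miyaoka's generic semipositivity theorem \cite{Mi}.

\begin{theorem}\label{semipos}
For $n\ge 2$, $c\ge 0$ and $\delta>0$ there exists $p_2(n,c,\delta)$ with the following property. Let $X$ be a smooth projective $n$-fold in characteristic $p\ge p_2(n,c,\delta)$ and let $L$ be an ample divisor such that $cL-K_X$ is nef. If $T_X$ contains a non-zero subsheaf $\cF$ with
$$c_1(\cF)L^{n-1}\ge \delta\cdot \rk \cF\cdot L^n,$$
then $X$ is separably uniruled.
\end{theorem}

The essential point here is separability. Uniruledness alone is compatible with $K_X=0$: the threefold of \cite[Theorem 1.3]{La3} is a unirational Calabi--Yau variety in characteristic $2$ whose tangent bundle is unstable.

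To prove Theorem \ref{semipos} we apply bend and break to a quotient of $X$ by a $1$-foliation. This covers $X$ by rational curves of bounded degree. Although the degree of $X$ is unbounded, we show that chains of these curves through a general point fill out a subvariety of bounded degree. These subvarieties are the fibres of an almost proper map. For large $p$ its generic fibre is geometrically reduced, and B\'ezout's theorem then leaves no room for inseparability.

All our constants can be computed from the proofs, but they are very large. We obtain nothing in small characteristics, and we do not treat $H^i(X,-L)$ for $3\le i<n$.

\subsection*{Relation to other work.}

The group $H^1(X,-L)$ can be studied by means of inseparable covers and bend and break; see \cite{Ek2}, \cite[Section II.6]{Ko} and the recent work \cite{KT2} on threefolds. The new content of Theorem \ref{main} concerns $H^2(X,-L)$. Its vanishing was known for Calabi--Yau threefolds of finite height \cite{Yo}, for smooth Fano threefolds \cite{SB}, \cite{KT1}, and for threefolds of Fano type in large characteristic \cite{Ji}.

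The use of the Cartier operator in Section \ref{sec-vanishing} follows Shepherd-Barron \cite{SB}. The passage from an unstable tangent bundle to rational curves in Section \ref{sec-foliation} goes back to Miyaoka and Shepherd-Barron, and in a fixed characteristic it relies on the estimates of \cite{La1} (see also \cite{La2}). Section \ref{sec-loci} is auxiliary. It adapts the method of Demailly \cite{De} and of Ein, Lazarsfeld and Nakamaye \cite{ELN}, with the trace of Frobenius in place of differentiation. Propagating multiplicities along chains of curves is an idea used by Nadel \cite{Na} for Fano varieties.

\subsection*{Notation}

Unless stated otherwise, varieties are integral and defined over an algebraically closed field $k$ of characteristic $p>0$, and points are closed. The absolute Frobenius morphism is denoted by $F$, and $q=p^e$ is always a power of $p$. We write $\ord_xs$ for the order of vanishing of a section $s$ at a point $x$, and $\fm_x^{[q]}$ for the ideal generated by the $q$-th powers of elements of $\fm_x$. For divisors, $A\preceq B$ means that $B-A$ is nef. By Mori's cone theorem we have $-K_X\preceq (n+1)L$ for every ample divisor $L$ on a smooth projective $n$-fold $X$.

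\section{Preliminaries}

\subsection{Slopes and $1$-foliations}\label{sub-slopes}

Let $X$ be a smooth projective $n$-fold with an ample divisor $L$. For a torsion free sheaf $\cE$ of rank $r>0$ we set $\mu(\cE)=c_1(\cE)L^{n-1}/r$ and
$$\mu^\infty_{\max}(\cE)=\lim_{e\to\infty} p^{-e}\mu_{\max}(F^{e*}\cE),\qquad
\mu^\infty_{\min}(\cE)=\lim_{e\to\infty} p^{-e}\mu_{\min}(F^{e*}\cE).$$

\begin{theorem}\label{Langer}
\emph{(see \cite[Corollary 2.5 and Theorems 2.7, 5.1, 6.1]{La1})}
\begin{enumerate}
\item If $M$ is nef and $T_X(M)$ is globally generated, then both $\mu^\infty_{\max}(\cE)-\mu_{\max}(\cE)$ and $\mu_{\min}(\cE)-\mu^\infty_{\min}(\cE)$ are at most $\frac{r-1}{p-1}ML^{n-1}$.
\item Every non-zero torsion free quotient of $\cE\otimes\cE$ has slope at least $2\mu^\infty_{\min}(\cE)$.
\item If $c_1(\cE)\equiv 0$, then $2r\, c_2(\cE)L^{n-2}\cdot L^n\ge r^2\mu^\infty_{\max}(\cE)\,\mu^\infty_{\min}(\cE)$.
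\end{enumerate}
\end{theorem}

A \emph{$1$-foliation} is a saturated subsheaf $\cF\subset T_X$ closed under Lie brackets and $p$-th powers. It determines a normal projective variety $Y=X/\cF$ and finite morphisms $\pi:X\to Y$ and $g:Y\to X$ with $g\pi=F$. Outside of a subset of codimension at least $2$, the variety $Y$ is smooth and
\begin{equation}\label{canonical}
\pi^*K_Y\sim K_X-(p-1)c_1(\cF)
\end{equation}
(see \cite[Corollary 3.4]{Ek1}).

\subsection{Rational curves}

A non-constant map $f:\PP^1\to X$ to a smooth variety is \emph{free} if $f^*T_X$ is globally generated. A smooth projective variety is separably uniruled if and only if a free rational curve passes through its general point (see \cite[Theorem IV.1.9]{Ko}).

\begin{theorem}\label{MM}
\emph{(Miyaoka--Mori; see \cite[Theorem II.5.8]{Ko})}
Let $Y$ be a projective $n$-fold with a nef divisor $A$, and let $C$ be a smooth projective curve in the smooth locus of $Y$ with $K_YC<0$. Then every point of $C$ lies on a rational curve $R$ with $AR\le 2n\, AC/(-K_YC)$.
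\end{theorem}

The next result is due to Campana and to Koll\'ar, Miyaoka and Mori. It is \cite[Theorem IV.4.16]{Ko}, applied to the proper family of connected $1$-cycles of degree at most $d$ with rational components.

\begin{theorem}\label{quotient}
Let $X\subset\PP^N$ be a smooth projective $n$-fold and let $d\ge 1$ be an integer. Call two points equivalent if they can be joined by a chain of rational curves of degree at most $d$. Then there exist a dense open subset $X^\circ\subset X$ and a proper surjective morphism $X^\circ\to S$ whose fibres are equivalence classes. Any two points of a fibre can be joined by such a chain of length at most $2^nd$.
\end{theorem}

\subsection{Purely inseparable base change}

\begin{theorem}\label{PW}
\emph{(see \cite[Theorem 1.1]{PW} and \cite[Theorem 4.2]{Ta})}
Let $X\to S$ be a projective surjective morphism of smooth varieties, and let $V$ be its generic fibre over $\kappa=k(S)$. Assume that $H^0(V,\cO_V)=\kappa$. Let $Y$ be the normalization of $(V_{\bar\kappa})_{\rm red}$ and let $\varphi:Y\to V$ be the natural map. Then
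$$\varphi^*K_V\sim K_Y+(p-1)C$$
for an effective Weil divisor $C$. If $V$ is not geometrically normal, then $C\neq 0$.
\end{theorem}

\subsection{Degrees}\label{sub-degrees}

Let $\kappa$ be an arbitrary field. The degree of an integral closed subscheme $P\subset\AA^N_\kappa$ is the degree of its projective closure, computed from the Hilbert polynomial over $\kappa$. We use the following standard facts.

\begin{enumerate}
\item If a closed subset of $\AA^N_\kappa$ is defined by polynomials of degree at most $D$, then its reduced irreducible components have degree at most $D^N$. Indeed, the sum of the numbers $D^{\dim P}\deg P$ over all components $P$ does not increase when we impose one more equation.
\item Let $P'$ be the closure of the image of $P$ under a linear map. Then $\deg P'\le\deg P$. If $\dim P'=\dim P$, then also $[\kappa(P):\kappa(P')]\le\deg P$.
\item A geometrically integral projective variety of dimension at most $n$ and degree at most $D$ spans a linear space of dimension at most $D+n$. It is cut out set-theoretically by forms of degree at most $D$.
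\end{enumerate}

\section{Sections with a point of large multiplicity}\label{sec-loci}

In this section $X$ is a smooth projective $n$-fold and $H$ is a very ample divisor with $K_X\preceq H$. Degrees are computed with respect to $H$. We set $G=K_X+(n+1)H$. Then $G\preceq (n+2)H$, so $(n+3)H-G$ is ample.

\begin{lemma}\label{trace}
Let $u\ge 1$ be an integer, let $y\in X$, and let $s\in H^0(X,quH)$ be a section whose germ at $y$ is not in $\fm_y^{[q]}$. Then there exists $s'\in H^0(X,G+uH)$ such that $s'(y)\ne 0$ and
$$\ord_xs'\ge \frac{\ord_xs}{q}-n\quad\hbox{for all }x\in X.$$
\end{lemma}

\begin{proof}
Choose sections $z_0,\dots,z_n$ of $H$ such that $z_0(y)\neq0$ and $t_i=z_i/z_0$, $1\le i\le n$, are regular parameters at $y$. Set $dt=dt_1\wedge\dots\wedge dt_n$. Then
$$\rho=z_0^{n+1}dt=\sum_i(-1)^iz_i\,dz_0\wedge\dots\wedge\widehat{dz_i}\wedge\dots\wedge dz_n$$
is a global section of $G$. In $\cO_{X,y}$ we can write $s/z_0^{qu}=\sum_a c_a^qt^a$, where $a$ runs over $\{0,\dots,q-1\}^n$. By assumption $c_a(y)\neq 0$ for some $a$. For this $a$ consider
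$$\sigma=s\cdot\rho\cdot z_0^{\,q-1+a_1+\dots+a_n}\prod_{i=1}^nz_i^{\,q-1-a_i}\in H^0(X,K_X+q(u+n+1)H).$$
Let $s'$ be the image of $\sigma$ under the trace map $\Tr:F^e_*\omega_X\to\omega_X$ twisted by $(u+n+1)H$. The trace sends $(t_1\cdots t_n)^{q-1}dt$ to $dt$, and it kills $t^bdt$ unless all $b_i\equiv-1 \pmod q$. Hence $s'=z_0^{u+n+1}c_a\,dt$ near $y$, so $s'(y)\ne0$.

For every $x$ and $j\ge0$ we have $\fm_x^{q(j+n)}\subset(\fm_x^{j+1})^{[q]}$, and $\Tr$ maps $(\fm_x^{j+1})^{[q]}\omega_X$ into $\fm_x^{j+1}\omega_X$. This gives the inequality.
\end{proof}

For $x\in X$ and a real number $\tau>0$, let $B_x(\tau)$ be the set of common zeros of all sections $s\in H^0(X,lH)$, $l\ge1$, with $\ord_xs\ge l\tau$. This closed set contains $x$, it increases with $\tau$, and it may be equal to $X$.

\begin{lemma}\label{three}
Let $u\ge1$ be an integer and let $x,y\in X$.
\begin{enumerate}
\item If $s'\in H^0(X,G+uH)$ and $\ord_xs'\ge(u+n+3)\tau$, then $s'$ vanishes on $B_x(\tau)$.
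\item If $y\in B_x(\tau)$, $s\in H^0(X,quH)$ and $\ord_xs\ge q((u+n+3)\tau+n)$, then $s\in\fm_y^{[q]}$.
\item Let $s\in H^0(X,lH)$ satisfy $\ord_xs\ge l\tau$ and $\ord_ys\le ld$. Let $0<w\le u$ be a real number with $wd<1$. Then there exists $s'\in H^0(X,G+uH)$ with $s'(y)\neq0$ and $\ord_xs'\ge w\tau-n-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $s'$ is as in 1 and $s'(y)\ne0$. For large $l$ choose a section $g$ of $l((n+3)H-G)$ with $g(y)\neq0$. The section $(s')^lg$ of $l(u+n+3)H$ shows that $y\notin B_x(\tau)$. This proves 1, and 2 follows from 1 and Lemma \ref{trace}.

To prove 3, take $q\ge l\tau$, set $j=\lfloor qw/l\rfloor$, and choose a section $z$ of $H$ with $z(y)\neq0$. The section $s^jz^{qu-jl}$ of $quH$ has order at most $qwd<q$ at $y$, so it is not in $\fm_y^{[q]}$. Its order at $x$ is at least $(qw-l)\tau\ge q(w\tau-1)$. It remains to apply Lemma \ref{trace}.
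\end{proof}

\begin{lemma}\label{chain}
Let $y\in B_x(\tau)$ and let $\Gamma$ be an irreducible curve of degree at most $d$ through $y$. Then $\Gamma\subset B_x(\tau')$ for $\tau'=(d+1)((n+4)\tau+n+1)$.
\end{lemma}

\begin{proof}
Otherwise some $s\in H^0(X,lH)$ with $\ord_xs\ge l\tau'$ does not vanish identically on $\Gamma$. Then $\ord_ys\le ld$. Lemma \ref{three}.3 with $u=1$ and $w=1/(d+1)$ gives a section $s'$ of $G+H$ with $s'(y)\ne0$ and $\ord_xs'\ge(n+4)\tau$. This contradicts Lemma \ref{three}.1.
\end{proof}

The bound in the next proposition does not involve the degree of $X$.

\begin{proposition}\label{bounded}
Every irreducible closed subset $Z\subset B_x(\tau)$ of positive dimension is contained in a subvariety $W\subset X$ with
$$\deg W\le \left(3(n+2)^3(\tau+1)\right)^n.$$
\end{proposition}

\begin{proof}
Let us set
$$v=n(n+3),\qquad b=v+n+2,\qquad u=n(b+1),\qquad \tau_j=\left(1+\tfrac1n\right)^j(\tau+1)-1$$
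for $0\le j\le n$. Since $\tau_{j+1}=(1+\frac1n)\tau_j+\frac1n$, we have
\begin{equation}\label{step}
v\tau_{j+1}-n-1\ge(v+n+3)\tau_j.
\end{equation}
Choose irreducible components $W_j$ of $B_x(\tau_j)$ so that $Z\subset W_0\subset\dots\subset W_n$. Their dimensions lie between $1$ and $n$, so $W_j=W_{j+1}$ for some $j$. We fix this $j$ and set $W=W_j$.

Let $\Sigma$ be the space of sections of $G+vH$ that vanish on $W$. If $y\notin B_x(\tau_{j+1})$, then Lemma \ref{three}.3, with $d=0$ and with $v$ in place of both $u$ and $w$, gives a section of $G+vH$ that does not vanish at $y$ and has order at least $v\tau_{j+1}-n-1$ at $x$. By (\ref{step}) and Lemma \ref{three}.1, this section belongs to $\Sigma$. So the common zero locus of $\Sigma$ lies between $W$ and $B_x(\tau_{j+1})$, and $W$ is one of its irreducible components.

Intersecting $W$ with $\dim W$ general hyperplanes, we get a set $Y$ of $\deg W$ distinct points. They are isolated points of the common zero locus of $\Sigma$ and the hyperplanes. Hence for every irreducible curve $\Gamma$ meeting $Y$, there is a divisor in $|G+vH|$ or in $|H|$ that contains $Y$ but not $\Gamma$. Since $G+vH\preceq bH$, we obtain
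$$\sum_{y\in Y}\mult_y\Gamma\le b\,H\Gamma.$$
So $bH-E$ is nef on the blow up of $X$ along $Y$, where $E$ is the exceptional divisor. As $u>nb$ and $H-\eta E$ is ample for small $\eta>0$, the divisor $uH-nE$ is ample. By Serre's vanishing we have $H^1(X,I_Y^{nq}(quH))=0$ for large $q$. Since $\fm_y^{nq}\subset\fm_y^{[q]}$, the restriction map
$$H^0(X,quH)\to\bigoplus_{y\in Y}\cO_{X,y}/\fm_y^{[q]}$$
is then surjective. Its target has dimension $q^n\deg W$.

Set $t=(u+n+3)\tau_j+n$. As $Y\subset B_x(\tau_j)$, Lemma \ref{three}.2 shows that the kernel contains all sections of order at least $qt$ at $x$. Therefore
$$q^n\deg W\le\binom{\lceil qt\rceil+n-1}{n}.$$
Letting $q\to\infty$ we get $\deg W\le t^n$. Finally, $u+n+3=(n+3)(n^2+n+1)\le(n+2)^3$ and $\tau_j+1\le3(\tau+1)$, so $t\le 3(n+2)^3(\tau+1)$.
\end{proof}

We can now produce the polarization that will be used in the proofs of the main theorems.

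\begin{lemma}\label{very-ample}
For $n\ge1$ and $c\ge0$ there exists a positive integer $r=r(n,c)$ such that $K_X+rL$ is very ample for every smooth projective $n$-fold $X$ and every ample divisor $L$ with $K_X\preceq cL$.
\end{lemma}

\begin{proof}
Set $\tau=4n+1$, let $D$ be the bound of Proposition \ref{bounded}, and take $r\ge\max(D+n+2,c+2)$. The divisor $K_X+mL$ is very ample for large $m$. So it is enough to show that if $m>r$ and $H=K_X+mL$ is very ample, then so is $K_X+(m-1)L$.

We have $K_X\preceq H$ and $(m-n-1)L\preceq H$. Hence every subvariety of positive dimension has degree greater than $D$, and by Proposition \ref{bounded} no $B_x(\tau)$ contains a curve. On the other hand, an irreducible curve $\Gamma$ with $H\Gamma<\tau\mult_x\Gamma$ would lie in $B_x(\tau)$. So all Seshadri constants of $H$ are at least $4n+1$. Since $H\preceq(m+c)L$, all Seshadri constants of $(m-1)L$ are at least
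$$(4n+1)\frac{m-1}{m+c}>2n.$$
By \cite[Corollary 3.2]{MS}, if all Seshadri constants of an ample divisor $A$ exceed $2n$, then $K_X+A$ is very ample.
\end{proof}

\section{Rational curves of bounded degree}

\begin{theorem}\label{separable}
For positive integers $n$ and $d$ there exists $p_3(n,d)$ with the following property. Let $X$ be a smooth projective $n$-fold in characteristic $p\ge p_3(n,d)$ and let $H$ be a very ample divisor with $K_X\preceq H$. If a general point of $X$ lies on a rational curve of $H$-degree at most $d$, then $X$ is separably uniruled.
\end{theorem}

\begin{proof}
Embed $X$ by $|H|$ and let $X^\circ\to S$ be as in Theorem \ref{quotient}. Its fibres are connected, so the Stein factorization does not change them as sets. After passing to it and shrinking $S$, we can assume that $S$ is smooth and that the generic fibre $V$ satisfies $H^0(V,\cO_V)=\kappa$, where $\kappa=k(S)$. Then $V$ is a regular, geometrically irreducible, projective $\kappa$-scheme of some dimension $m\ge1$. We can also assume that the reduced closed fibres are irreducible and have the same degree as $(V_{\bar\kappa})_{\rm red}$. A hat will denote the affine cone.

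\medskip

\emph{Step 1. A reduced closed fibre $Z$ has degree at most $D=D(n,d)$.}

Fix $x\in Z$ and set $\ell=2^nd$. Every point of $Z$ is joined to $x$ by a chain of at most $\ell$ rational curves of degree at most $d$. Starting with $x\in B_x(1)$ and applying Lemma \ref{chain} $\ell$ times, we get $Z\subset B_x(\tau)$ for some $\tau=\tau(n,d)$. By Proposition \ref{bounded}, $Z$ lies in a subvariety $W\subset X$ whose degree is bounded by an integer $D_1=D_1(n,d)$. By Subsection \ref{sub-degrees}, the cone $\hat W$ lies in a vector space of dimension at most $D_1+n+1$, where it is defined by forms of degree at most $D_1$.

Let $T$ be the set of tuples $(f_1,\dots,f_\ell)$ of polynomial maps $f_i:\AA^1\to\hat W$ of degree at most $d$, such that $f_1(0)$ lies on the line $\hat x$ and $f_i(1)=f_{i+1}(0)$ for $i<\ell$. It is defined by equations of degree at most $D_1$ in the coefficients of the $f_i$. Hence its components have degree at most
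$$D=D_1^{\,\ell(d+1)(D_1+n+1)}.$$
Let $T^\circ\subset T$ be the open subset on which all $f_i(0)$ and $f_i(1)$ are non-zero. A point of $T^\circ$ defines a chain of rational curves of degree at most $d$ starting at $x$, so $f_\ell(1)\in\hat Z$. Conversely, every such chain is contained in $Z\subset W$. If its length is at most $\ell$, we can lift it to $T^\circ$ by parametrizing its members, rescaling the $f_i$, and appending constant maps. So the linear map $(f_i)\mapsto f_\ell(1)$ sends $T^\circ$ onto $\hat Z-\{0\}$. Thus $\hat Z$ is the closure of a linear image of a component of $T$, and $\deg Z\le D$.

\medskip

\emph{Step 2. If $p-1>(n+2)D$, then $V$ is geometrically integral.}

We use the notation of Theorem \ref{PW}, and we denote by $H_Y$ the pull-back of $H$ to $Y$. By Step 1 we have $H_Y^m\le D$. A general linear projection gives a finite separable map $Y\to\PP^m_{\bar\kappa}$, so $K_Y+(m+1)H_Y$ is linearly equivalent to an effective divisor. Moreover, $\varphi^*K_V\preceq H_Y$, since $K_V\sim K_X|_V$. Therefore
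$$(p-1)\,CH_Y^{m-1}=(\varphi^*K_V-K_Y)H_Y^{m-1}\le(m+2)H_Y^m\le(n+2)D.$$
This forces $C=0$, so $V$ is geometrically normal. In particular, $V$ is geometrically integral and its degree over $\kappa$ is at most $D$.

\medskip

\emph{Step 3. If in addition $p>D^{(d+1)(D+n+1)}$, then $X$ is separably uniruled.}

The cone $\hat V$ lies in a $\kappa$-vector space of dimension at most $D+n+1$, where it is defined by forms of degree at most $D$. Let $Q$ be the closed subset of an affine space over $\kappa$ that parametrizes polynomial maps $f:\AA^1\to\hat V$ of degree at most $d$. Let $Q^\circ\subset Q$ be the open subset on which $f(0)$ and $f(1)$ are linearly independent.

Maps $\PP^1\to X$ of degree at most $d$ form a scheme of finite type, and those that meet $X^\circ$ land in fibres of $X^\circ\to S$. So by assumption a rational curve of degree at most $d$ in $V$ passes through the geometric generic point of $V$. This means that $f\mapsto f(0)$ defines a dominant map $Q^\circ\to\hat V$. Let $P$ be a reduced irreducible component of $Q$ that meets $Q^\circ$ and dominates $\hat V$. By Subsection \ref{sub-degrees} we have
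$$\deg P\le D^{(d+1)(D+n+1)}<p.$$

Choose a transcendence basis of $\kappa(\hat V)/\kappa$ among the coordinates of $f(0)$. Complete it to a transcendence basis of $\kappa(P)/\kappa$ by adding further coefficients $t_1,\dots,t_s$ of $f$. This basis defines a generically finite linear projection of $P$, so
$$[\kappa(P):\kappa(\hat V)(t_1,\dots,t_s)]\le\deg P<p.$$
Hence $\kappa(P)$ is separable over $\kappa(\hat V)$, and so also over $\kappa(V)=k(X)$.

The generic point of $P$ defines a non-constant rational curve over $\kappa(P)$. Spreading it out, we get a smooth $k$-variety $U$ with function field $\kappa(P)$ and a family $h:\PP^1\times U\to X$ of non-constant maps. By separability we can assume that $h(0,\cdot):U\to X$ is smooth. Then for every $t\in U$ the composition
$$T_tU\to H^0(\PP^1,h_t^*T_X)\to T_{h_t(0)}X$$
is surjective. A vector bundle on $\PP^1$ that is generated by global sections at one point is globally generated. So all the curves $h_t$ are free, and they cover a dense open subset of $X$.
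\end{proof}

\section{Positive subsheaves of the tangent bundle}\label{sec-foliation}

In this section and the next one, $X$ is a smooth projective $n$-fold, $n\ge2$, and $L$ is an ample divisor with $K_X\preceq cL$. Slopes are computed with respect to $L$. With $r$ as in Lemma \ref{very-ample}, we set
$$H=K_X+rL,\qquad M=K_X+2nH,\qquad a=r+c,\qquad b=c+2na.$$
Then $H$ is very ample, $K_X\preceq H\preceq aL$ and $M\preceq bL$. The numbers $a$ and $b$ depend only on $n$ and $c$.

\begin{lemma}\label{forms}
The bundles $(\bigwedge^jT_X)(M)$, $0\le j\le n$, are globally generated. In particular, if $A$ is a divisor with $AL^{n-1}>bL^n$, then $H^0(X,\Omega_X^j(-A))=0$.
\end{lemma}

\begin{proof}
Since $H$ is very ample, $\Omega_X(2H)$ is globally generated. Hence so is $(\bigwedge^jT_X)(M)\simeq\Omega_X^{n-j}(2nH)$. By duality $\Omega^j_X$ embeds into a direct sum of copies of $\cO_X(M)$, which gives the second assertion.
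\end{proof}

\begin{proof}[Proof of Theorem \ref{semipos}]
We can assume that $\cF$ is the maximal destabilizing subsheaf of $T_X$ (possibly $\cF=T_X$). Then $\cF$ is saturated and semistable, and $\mu(\cF)\ge\delta L^n$. Suppose that
$$(p-1)\delta>2nb.$$
Theorem \ref{Langer}.1 gives $\mu^\infty_{\min}(\cF)>\mu(\cF)/2$. By Theorem \ref{Langer}.2, every non-zero torsion free quotient of $\cF\otimes\cF$ has slope greater than $\mu(\cF)$. The same holds for $F^*\cF$, as $\mu_{\min}(F^*\cF)\ge p\mu^\infty_{\min}(\cF)$. But all non-zero subsheaves of $T_X/\cF$ have slope less than $\mu(\cF)$. So the $\cO_X$-linear map $\cF\otimes\cF\to T_X/\cF$ induced by the Lie bracket is zero. The $p$-th power then induces an $\cO_X$-linear map $F^*\cF\to T_X/\cF$, which is zero as well. Hence $\cF$ is a $1$-foliation.

Let $Y$, $\pi$ and $g$ be as in Subsection \ref{sub-slopes}. The divisors $H_Y=g^*H$ and $L_Y=g^*L$ are ample, and $\pi^*H_Y\sim pH$, $\pi^*L_Y\sim pL$. Let $C\subset Y$ be a general complete intersection curve cut out by large multiples of $L_Y$. It is smooth and lies in the smooth locus of $Y$. Since $(p-1)\delta>2c$, we have
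$$\left((p-1)c_1(\cF)-K_X\right)L^{n-1}\ge((p-1)\delta-c)L^n\ge\frac{p\delta}{4}L^n.$$
So (\ref{canonical}) shows that $K_YC<0$ and
$$\frac{H_YC}{-K_YC}=\frac{pHL^{n-1}}{((p-1)c_1(\cF)-K_X)L^{n-1}}\le\frac{4a}{\delta}.$$
By Theorem \ref{MM}, a general point of $Y$ lies on a rational curve $R$ with $H_YR\le d:=\lceil 8na/\delta\rceil$.

Let $R'$ be the reduced preimage of $R$ in $X$. The Frobenius morphism of $R'$ factors through $R$, so $R'\to R$ is purely inseparable of degree $1$ or $p$. Therefore $R'$ is rational and
$$p\,HR'=\pi^*H_Y\cdot R'\le p\,H_YR\le pd.$$
If also $p\ge p_3(n,d)$, then Theorem \ref{separable} shows that $X$ is separably uniruled.
\end{proof}

\begin{corollary}\label{BS}
Assume in addition that $K_XL^{n-1}\le(1-\epsilon)L^n$ for some $\epsilon>0$. If $p\ge p_2(n,c,\epsilon/(n-1))$, then $H^0(X,\Omega_X(-L))=0$.
\end{corollary}

\begin{proof}
A non-zero section $\theta$ of $\Omega_X(-L)$ gives a non-zero map $T_X\to\cO_X(-L)$. Its kernel $\cF$ has rank $n-1$ and
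$$c_1(\cF)L^{n-1}\ge(L-K_X)L^{n-1}\ge\epsilon L^n.$$
By Theorem \ref{semipos} there is a free rational curve $f:\PP^1\to X$ through a point at which $\theta$ does not vanish. We get a non-zero map from the globally generated bundle $f^*T_X$ to the negative line bundle $f^*\cO_X(-L)$, which is impossible.
\end{proof}

\section{Kodaira vanishing}\label{sec-vanishing}

Let $B^j\subset Z^j\subset F_*\Omega_X^j$ be the $\cO_X$-modules of locally exact and of closed forms. The de Rham differential and the Cartier operator give exact sequences
\begin{gather}
0\to\cO_X\to F_*\cO_X\to B^1\to0,\label{s1}\\
0\to B^1\to Z^1\to\Omega_X\to0,\label{s2}\\
0\to Z^1\to F_*\Omega_X\to B^2\to0.\label{s3}
\end{gather}

\begin{lemma}\label{H1}
If $A$ is an ample divisor with $pAL^{n-1}>bL^n$, then $H^1(X,-A)=0$.
\end{lemma}

\begin{proof}
For every $q=p^e$ with $e\ge0$, Lemma \ref{forms} gives $H^0(B^1(-qA))\subset H^0(\Omega_X(-pqA))=0$. By (\ref{s1}) the map $H^1(X,-qA)\to H^1(X,-pqA)$ is injective. For large $q$ these groups vanish by Serre's duality and vanishing.
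\end{proof}

\begin{lemma}\label{H1Omega}
If $m>(n+1)(b+1)$, then $H^1(X,\Omega_X(-mL))=0$.
\end{lemma}

\begin{proof}
By Lemma \ref{forms} there is an exact sequence of vector bundles
$$0\to\cS\to\cO_X^N\to T_X(M)\to0$$
with $N>n$. The bundle $\cS^*$ is globally generated and its determinant is
$$\Delta=nM-K_X\preceq(nb+n+1)L.$$
Hence $\cS(\Delta)\simeq\bigwedge^{N-n-1}\cS^*$ is globally generated, and $\cS^*$ embeds into a direct sum of copies of $\cO_X(\Delta)$. Set $A=mL-M$. After dualizing and twisting we get
$$0\to\Omega_X(-mL)\to\cO_X(-A)^N\to\cS^*(-A)\to0.$$
We have $(m-b)L\preceq A$ and $m-b>nb+n+1$. So $A$ is ample and $(\Delta-A)L^{n-1}<0$, which gives $H^0(\cS^*(-A))=0$. Since $H^1(X,-A)=0$ by Lemma \ref{H1}, the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iso}]
Assume that $p>(n+1)(b+1)$. By Lemma \ref{H1} we have $H^1(X,-L)=H^1(X,-pL)=0$.

Let $q=p^e$ with $e\ge0$. Lemmas \ref{forms} and \ref{H1Omega} give
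$$H^0(\Omega_X(-pqL))=H^0(\Omega_X^2(-pqL))=H^1(\Omega_X(-pqL))=0.$$
In particular, $H^0(B^2(-qL))=0$. So (\ref{s3}) gives $H^0(Z^1(-qL))=H^1(Z^1(-qL))=0$, and then (\ref{s2}) gives
\begin{equation}\label{connecting}
H^0(\Omega_X(-qL))\simeq H^1(B^1(-qL)).
\end{equation}
For $q\ge p$ the left hand side vanishes by Lemma \ref{forms}, so by (\ref{s1}) the map $H^2(X,-qL)\to H^2(X,-pqL)$ is injective. As $n\ge3$, these groups vanish for large $q$. Therefore $H^2(X,-pL)=0$. Now (\ref{s1}) gives $H^1(B^1(-L))\simeq H^2(X,-L)$, and we conclude by (\ref{connecting}) with $q=1$.
\end{proof}

Combining Theorem \ref{iso} with Corollary \ref{BS}, we get the following more general version of Theorem \ref{main}.

\begin{theorem}\label{main'}
Let $n\ge3$, $c\ge0$ and $\epsilon>0$. Let $X$ be a smooth projective $n$-fold and let $L$ be an ample divisor such that $cL-K_X$ is nef and $K_XL^{n-1}\le(1-\epsilon)L^n$. If
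$$p\ge\max\left(p_1(n,c),\,p_2(n,c,\epsilon/(n-1))\right),$$
then $H^i(X,-L)=0$ for $i\le2$.
\end{theorem}

Theorem \ref{main} follows from the case $n=3$, $c=1$ by Serre's duality.

\begin{proof}[Proof of Corollary \ref{CY}]
Assertion 1 is Theorem \ref{main} with $\epsilon=1$. Assertion 3 is the same theorem with $\epsilon=1/2$ and $L=(m-1)K_X$.

Now let $K_X\equiv0$, so that we can take $c=0$. A free rational curve has positive anticanonical degree, so $X$ is not separably uniruled. For $p\ge p_2(3,0,1/6)$, Theorem \ref{semipos} gives $\mu_{\max}(T_X)<L^3/6$. As $T_X$ has rank $3$ and degree $0$, we also have $\mu_{\min}(T_X)>-L^3/3$. If moreover $p-1\ge12b$, then Theorem \ref{Langer}.1 gives
$$0\le\mu^\infty_{\max}(T_X)\le L^3/3,\qquad 0\le-\mu^\infty_{\min}(T_X)\le L^3/2.$$
By Theorem \ref{Langer}.3 we get $c_2(X)L\ge-L^3/4$. Assertion 1, applied to $L-K_X$, and the Riemann--Roch theorem now give
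$$h^0(X,L)=\chi(X,L)=\frac{L^3}{6}+\frac{c_2(X)L}{12}\ge\frac{7}{48}L^3>\frac{L^3}{7}.\qedhere$$
\end{proof}

\section{Frobenius pull-backs of Kodaira fibrations}

The following example is a $3$-dimensional version of a construction of Szpiro \cite{Sz}.

\begin{proposition}\label{sharp}
For every sufficiently large $p$ and every $\epsilon>0$, there exist a smooth projective threefold $X$ in characteristic $p$ and an ample divisor $L$ such that $(1+\epsilon)L-K_X$ is nef and $H^1(X,K_X+L)\neq0$.
\end{proposition}

\begin{proof}
Iterating Kodaira's construction (see \cite[Section 2.C]{HM}), one obtains a smooth projective complex surface carrying a smooth family of curves of genus at least $2$ with finite moduli map. Let $f_0:X_0\to B$ be a reduction of this family modulo a large prime $p$, with the same properties. The relative dualizing sheaf of the universal stable curve is nef, and it is big on every subvariety not contained in the boundary (see \cite[Theorem 0.4 and Section 4]{Ke}). So $K_{X_0/B}$ is ample by the Nakai--Moishezon criterion. Choose $\lambda>0$ with $f_0^*K_B\preceq\lambda K_{X_0/B}$.

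Let $f:X\to B$ be the base change of $f_0$ by $F^e:B\to B$, and let $g:X\to X_0$ be the projection. Then $X$ is a smooth projective threefold and $L=K_{X/B}=g^*K_{X_0/B}$ is ample. Since $g^*f_0^*K_B=qf^*K_B$, we have
$$K_X=L+f^*K_B\preceq\left(1+\frac{\lambda}{q}\right)L.$$
Take $q$ so large that $\lambda/q\le\min(\epsilon,1)$. The differential $g^*\Omega_{X_0}\to\Omega_X$ kills $g^*f_0^*\Omega_B$. So it induces a map $\cO_X(L)\to\Omega_X$, which splits the projection $\Omega_X\to\Omega_{X/B}$. Thus $H^0(X,\Omega_X(-L))\neq0$. For $p\ge p_1(3,2)$, Theorem \ref{iso} gives $H^2(X,-L)\neq0$, and the assertion follows by Serre's duality.
\end{proof}

\begin{question}
\begin{enumerate}
\item What is the smallest $p_0$ for which Kodaira's vanishing holds on all Calabi--Yau threefolds in characteristic $p\ge p_0$?
\item Does it hold on all Calabi--Yau $n$-folds once $p$ is large in terms of $n$?
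\end{enumerate}
\end{question}

\end{document}
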